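\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Cross}{Cross}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\RNC}{\mathsf{RNC}}
\newcommand{\out}{\mathrm{out}}

\title{Sampling Graphs with Arbitrary Degrees\\ in Polylogarithmic Parallel Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

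\begin{document}
\maketitle

\begin{abstract}
We show that simple graphs with a prescribed degree sequence can be sampled and approximately counted in $\RNC$, with no assumption on the sequence. On $n$ vertices and with error $\epsilon$, our algorithm has depth $O(\log^3(n/\epsilon))$ and work $\poly(n/\epsilon)$. The same holds for directed graphs and for binary matrices with given row and column sums. For arbitrary undirected degree sequences, even polynomial-time algorithms were found only recently, and they rely on long sequential runs of Markov chains.

The main difficulty is that changing two degrees by one can change the number of graphs by an exponential factor. We prove that an external field always removes this instability. We then show that the field is local: after the vertices are suitably ordered, its increment across an interval is determined, up to $O(\log n)$, by a counting problem on that interval alone. This lets us compute the field in $O(\log n)$ rounds of doubling. Each round samples weighted matchings, which we do by exchanging alternating paths between independent samples.
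\end{abstract}

\section{Introduction}

Random graphs with given degrees are a standard null model for networks, and generating them is one of the oldest problems in the theory of sampling \cite{JS90,KTV99,Gre21}. In this work we ask whether the task is inherently sequential. \emph{Finding} a graph with given degrees is not: it reduces to perfect matching \cite{Tut54}, and so can be done with polylogarithmic depth and polynomial work \cite{MVV87}. Obtaining the \emph{uniform distribution} is harder. All previous polynomial-time samplers that we know of for arbitrary degrees run a Markov chain for polynomially many steps.

To see what can go wrong, consider $k\times k$ binary matrices whose row sums and column sums are both $(k,k-1,\dots,1)$. There is exactly one, the staircase. Now lower the first row sum and the first column sum by one. The missing unit can be passed from the first row to the first column through any increasing sequence of other rows, so there are at least $2^{k-1}$ matrices. A sampler that tolerates a few violated constraints will therefore almost never satisfy all of them. This is why the classical algorithm of Jerrum and Sinclair \cite{JS90} is restricted to \emph{P-stable} sequences, for which such perturbations increase the count by at most a polynomial factor \cite{JSM92}. For bipartite graphs one can repair the problem by learning a weight for each violation \cite{JSV04,BBV07}, but the weights are learned over polynomially many adaptive phases of annealing.

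There are thus two sources of sequentiality. Can the weights be learned in few rounds? And once they are known, can we sample without following a long trajectory? We answer both questions positively, which gives the first $\RNC$ algorithm that we are aware of for arbitrary degree sequences.

We allow a matching $F$ of forbidden pairs, which may be empty. A \emph{realization} of $d\in\Z^n$ is a simple graph on $\{1,\dots,n\}$ that has degree vector $d$ and no edge in $F$. Let $N(d)$ be the number of realizations.

\begin{theorem}\label{thm:main}
There is a randomized parallel algorithm which, given $d$ and $F$ with $N(d)>0$ and $\epsilon\in(0,1/2)$, outputs
\begin{enumerate}
\item a graph whose law is within total variation distance $\epsilon$ of the uniform distribution on realizations of $d$, and
\item a number that lies in $(1\pm\epsilon)N(d)$ with probability at least $1-\epsilon$.
\end{enumerate}
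It has depth $O(\log^3(n/\epsilon))$ and work $\poly(n/\epsilon)$.
\end{theorem}

Theorem~\ref{thm:main} is assembled from Propositions~\ref{prop:repair}, \ref{prop:gadget} and~\ref{prop:doubling}. Section~\ref{sec:overview} sketches the argument. Along the way we find that every degree sequence becomes P-stable once a suitable external field is applied.

\begin{corollary}\label{cor:stable}
If $N(d)>0$, there is $\gamma\in\mathbb{R}^n$ such that for all $d'\in\Z^n$,
\[ N(d')\le n^{O(\|d'-d\|_1)}\cdot 2^{\langle\gamma,\,d'-d\rangle}\cdot N(d), \]
with an absolute constant in the exponent.
\end{corollary}

Our base sampler is for weighted matchings. Given weights on the edges and vertices of a graph, the \emph{weight} of a matching is the product of the weights of its edges and of the vertices that it leaves unmatched. The published parallel samplers do not cover the degrees and weights that we need, so we give a full proof of the following tool in Section~\ref{sec:matchings}.

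\begin{theorem}\label{thm:matchings}
Let $\Lambda\ge2$, and let $H$ be a graph with at most $\Lambda$ vertices, edge weights in $(0,\Lambda]$ and vertex weights in $[1/\Lambda,1]$, all rationals with $\poly(\Lambda)$ bits. We can sample a matching proportionally to its weight, and estimate the total weight, with error $\epsilon$, in depth $O(\log^2(\Lambda/\epsilon))$ and work $\poly(\Lambda/\epsilon)$.
\end{theorem}

\begin{remark}
The exponent in our work bound is a very large absolute constant, which we have not tried to optimize. Theorem~\ref{thm:main} is a statement about parallel complexity, and the algorithm is not meant to compete with practical generators.
\end{remark}

\subsection{Applications}

The other standard versions of the problem are special cases of Theorem~\ref{thm:main}.

\begin{example}[Binary contingency tables]\label{ex:tables}
Given row sums $r_1,\dots,r_k$ and column sums $c_1,\dots,c_h$ with equal totals, give row $i$ the degree $r_i+k-1$ and column $j$ the degree $c_j$. The total degree of the rows exceeds that of the columns by $k(k-1)$. This forces the rows to form a clique and the columns an independent set. Realizations therefore correspond to binary matrices with the given margins, that is, to bipartite graphs with the given degrees.
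\end{example}

\begin{example}[Directed graphs]
A loopless directed graph with given out-degrees and in-degrees is a square binary matrix with given margins and zero diagonal. Use Example~\ref{ex:tables}, and let $F$ join row $i$ to column $i$ for each $i$.
\end{example}

\subsection{Related Work}

\subsubsection*{Graphs with Given Degrees}

Jerrum and Sinclair \cite{JS89,JS90} treated P-stable sequences by a reduction to matchings. Kannan, Tetali and Vempala \cite{KTV99} conjectured that the switch chain mixes rapidly for all sequences. This was proved for P-stable sequences in \cite{EGMMSS22}, and for all undirected sequences by OpenAI \cite{OAI26a}, with a mixing time of $2n^8$. Polynomial-time approximate counting follows from \cite{JSV04} in the bipartite and directed cases, and from the recent algorithm for perfect matchings in general graphs \cite{OAI26b,LM26} in the undirected case. Much faster mixing is known for sparse sequences \cite{Rob26}.

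Parallel generators have been studied mostly with practical aims \cite{BKM17,CHMPTW18,AMPT23}. They either produce a non-uniform output or parallelize batches of steps of a Markov chain, without a polylogarithmic bound on the number of batches needed. The configuration model with rejection gives an $\RNC$ sampler when the maximum degree is $O(\sqrt{\log n})$.

Our reduction uses several known devices. Erd\H{o}s, Gy\H{o}ri, Mezei, Mikl\'os and Solt\'esz \cite{EGMMS19} describe graphs close to the staircase by flows. Averaging over all pairings of a symmetric difference is a standard step in analyses of the switch chain \cite{CDG07}. Adding auxiliary edges of small weight, and reweighting violations, both go back at least to \cite{JSV04}; see \cite{OAI26b,DJ26} for recent uses of completion and scaling.

\subsubsection*{Parallel Sampling of Matchings}

Teng \cite{Ten95} found an obstruction to simulating the classical chain for perfect matchings in parallel, and the usual reduction from sampling to counting is also sequential \cite{AHSS21}. At a fixed activity, matchings can be sampled in $\RNC$ when the maximum degree is polylogarithmic \cite{HKLYZ26}. For arbitrary degrees, Miao and Yin \cite{MY26} obtain depth $\tilde O(\sqrt n)$ with nearly linear work.

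Exchanging alternating components between two matchings was proposed as a random process by Rabinovich, Sinclair and Wigderson \cite{RSW92}, and it is one of the moves in \cite{OAI26b,LM26}. The random marks in our version resemble those of field dynamics \cite{CFYZ21}. Our analysis uses the rectangle property of communication protocols, in the manner of information complexity \cite{BJKS04}.

\subsection{Overview of Techniques}\label{sec:overview}

We first encode a graph by the pairs on which it differs from a threshold graph determined by $d$. These pairs form a flow in a network whose nodes lie on a line and whose arcs all point toward a sink. We add \emph{spare} arcs of small weight between all pairs of nodes. A flow that uses $k$ of them can be repaired with $O(k)$ edge changes, so they increase the total weight by at most a factor of two (Proposition~\ref{prop:repair}).

The \emph{potential} of a node is the logarithm of the factor by which the total weight changes when the node sends one more unit to the sink. An exchange inequality shows that the potential controls every perturbation of the supplies. If we know it within $O(\log n)$, we can use it as an external field, and the problem reduces to Theorem~\ref{thm:matchings} (Proposition~\ref{prop:gadget}).

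The potential can have range $\Omega(n)$, as it does for the staircase, so we cannot afford to learn it by small corrections. Instead we use Lemma~\ref{lem:locality}: discarding everything outside an interval of nodes changes the potential differences inside the interval by only $O(\log n)$. This holds however long the interval is and however much flow crosses it. The potentials of two adjacent intervals can therefore be glued into a guess for their union. The guess is good enough for sampling, and the samples reduce its error to a constant before the next gluing.

Finally, we sample matchings along a geometric sequence of $O(\log n)$ vertex weights. We combine a poor sample at one weight with an independent sample at the previous weight. Lemma~\ref{lem:cross} shows that this divides the error of the first sample by four, while multiplying the error of the second by at most a constant. A binary tree of such operations with logarithmic height then suffices.

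\section{Preliminaries}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. Intervals of nodes, such as $[\ell,r]$ and $(\ell,r]$, consist of integers. For a random variable $A$, $\KL(A\,\|\,\mu)$ is the relative entropy of its law with respect to $\mu$.

To sample \emph{with error $\epsilon$} means to be within total variation distance $\epsilon$ of the target. To estimate with error $\epsilon$ means to be within a factor $1\pm\epsilon$ with probability at least $1-\epsilon$. We work on a PRAM with fair coins. Iterated sums, iterated products and quotients of numbers with polynomially many bits take logarithmic depth \cite{HAB02}. Biased coins are simulated to inverse polynomial accuracy, and every subroutine is cut off at its stated resource bounds.

\subsection{Entropy on Decision Trees}

Let $\psi(a,b)=a\ln(a/b)-a+b$, with $\psi(0,b)=b$ for $b\ge0$. This function is nonnegative and jointly convex. For a positive measure $\rho$ on a finite set and a function $f\ge0$, put
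\[ \Ent_\rho(f)=\inf_{c>0}\sum_x\rho(x)\,\psi(f(x),c). \]
The optimal $c$ is the $\rho$-average of $f$. If $\rho$ and $f\rho$ are probability measures, then $\Ent_\rho(f)=\KL(f\rho\,\|\,\rho)$.

Suppose that the set consists of the leaves of a rooted tree. For a node $z$, let $\rho(z)$ be the measure of the leaves below $z$, and let $f_\rho(z)$ be the $\rho$-average of $f$ over them.

\begin{definition}
Given a set of \emph{selected} internal nodes, the \emph{partial entropy} of $f$ is
\[ \Ent^*_\rho(f)=\sum_{z\text{ selected}}\ \sum_{z'\text{ child of }z}\rho(z')\,\psi\big(f_\rho(z'),f_\rho(z)\big). \]
\end{definition}

If all internal nodes are selected, the sum telescopes to $\Ent_\rho(f)$. Hence $0\le\Ent^*_\rho(f)\le\Ent_\rho(f)$. Partial entropy is also convex in $f$. The next proposition shows that a small change of $\rho$ cannot move much entropy onto the selected nodes, however deep the tree is.

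\begin{proposition}\label{prop:perturb}
If $|\rho'/\rho-1|\le\delta\le1/2$ at every leaf, then
\[ \Ent^*_{\rho'}(f)\le72\,\Ent^*_\rho(f)+2^{14}\delta^2\Ent_\rho(f). \]
\end{proposition}

\subsection{Ordered Networks}\label{sec:networks}

\begin{definition}
Fix an integer $Q\ge1$ and $\eta\in(0,1/2]$. A \emph{network} on $[\ell,r]$ is a finite set of arcs $u\to v$ with $\ell\le v<u\le r$, where parallel arcs are allowed. Node $\ell$ is the \emph{sink}. For each $u>v$, exactly $Q$ of the arcs $u\to v$ are designated \emph{spare}. Some non-spare arcs entering the sink may be grouped into disjoint pairs of \emph{twins}.

A \emph{flow} is any set $X$ of arcs. Its \emph{defects} are its spare arcs, together with its twins whose partners are not in $X$. Its weight is $w(X)=\eta^{\#\text{defects}}$.
\end{definition}

Let $e_u$ be the unit vectors of $\Z^{(\ell,r]}$, and put $e_\ell=0$. Define the \emph{supply} of a flow, the partition function, and the \emph{flux} across $k\in(\ell,r]$ by
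\[ \partial X=\sum_{(u\to v)\in X}(e_u-e_v),\qquad Z(x)=\sum_{X:\,\partial X=x}w(X),\qquad \phi_k(x)=\sum_{z\ge k}x_z. \]
Thus $\phi_k(\partial X)$ counts the arcs $u\to v$ of $X$ with $u\ge k>v$. We will use two simple facts repeatedly.
\begin{itemize}
\item Adding or removing one arc changes $w(X)$ by a factor in $[\eta,1/\eta]$.
\item If $u>v$ and all fluxes of $\partial X+e_u-e_v$ are at most $Q$, then some spare arc $u\to v$ is not in $X$.
\end{itemize}

\begin{definition}
A supply $b$ is \emph{admissible} if $0\le\phi_k(b)\le Q-1$ for all $k$. Its \emph{potential} is
\[ Y_u=\log\frac{Z(b+e_u)}{Z(b)},\qquad u\in[\ell,r]. \]
\end{definition}

Both partition functions are positive, since the spare arcs $k\to k-1$ realize any fluxes in $[0,Q]$. Throughout, $m\ge2$ is an upper bound on the number of arcs, and
\[ K=(m/\eta)^6. \]
The function $\log Z$ satisfies an approximate form of the exchange axiom of discrete convex analysis \cite{Mur03}.

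\begin{proposition}\label{prop:exchange}
If $x_a>x'_a$, then there is a node $c$, with $c=\ell$ or $x_c<x'_c$, such that
\[ Z(x)Z(x')\le K\cdot Z(x-e_a+e_c)\,Z(x'+e_a-e_c). \]
\end{proposition}

Propositions~\ref{prop:perturb} and~\ref{prop:exchange} are proved in Section~\ref{sec:proofs}.

Lastly, let $D$ be a loopless directed multigraph, and let $I$ be a set of nodes that are \emph{balanced}, meaning that in-degree equals out-degree. A \emph{routing} pairs up the entering and leaving arcs at each node of $I$. Following the pairs splits $D$ into closed trails and open trails. An open trail has its two ends outside $I$ and all its other nodes in $I$. The number of routings is $\prod_{z\in I}(\deg(z)/2)!$, which depends only on the underlying undirected graph. If one trail is reversed, the same pairs form a routing of the new digraph. An open trail can be retraced from its initial end using the pairs alone.

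\section{Parallel Sampling Algorithm}

\subsection{From Degree Sequences to Networks}\label{sec:reduction}

Assume that $n\ge2$, that $N(d)>0$, and that $d_1\ge\dots\ge d_n$. All graphs in this subsection avoid $F$. We write $\one_i$ for the unit vector of vertex $i$, and $\deg G$ for the degree vector of $G$.

Call $i$ \emph{high} if $i\le d_i+1$, and \emph{low} otherwise. The high vertices form a prefix. Give a high vertex the sign $s_i=+1$ and the key $d_i+1+\frac1{i+1}$. Give a low vertex the sign $s_i=-1$ and the key $i$. The keys are distinct. Let $p_i$ be $s_i$ times the rank of the key of $i$ in increasing order. Then $|p_1|,\dots,|p_n|$ is a permutation of $1,\dots,n$, we have $p_1>\dots>p_n$, and
\begin{equation}\label{eq:threshold}
\text{for }i\le j:\qquad p_i+p_j>0\iff j\le d_i+1.
\end{equation}
Indeed, if both vertices are high then $j\le d_j+1\le d_i+1$. If both are low then $j\ge i>d_i+1$. If only $i$ is high, then \eqref{eq:threshold} is the comparison of the two keys.

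Let $G_0$ consist of the pairs $ij\notin F$ with $p_i+p_j>0$. We build a network $\cN$ on $[0,n]$. For each pair $ij\notin F$, named so that $|p_i|>|p_j|$, we add
\begin{itemize}
\item one arc $|p_i|\to|p_j|$, if $s_i\ne s_j$;
\item the twins $|p_i|\to0$ and $|p_j|\to0$, if $s_i=s_j$.
\end{itemize}
We also add the spare arcs, and take
\[ Q=n^2,\qquad m=2n^4,\qquad \eta=\frac1{2mn^6},\qquad\text{so that }K=n^{O(1)}. \]

For a graph $G$, let $X(G)$ consist of the arcs of the pairs in $G\triangle G_0$. This is a bijection between graphs and flows without defects. Let $\sigma$ be the signed permutation with $\sigma(\one_i)=s_ie_{|p_i|}$. An allowed pair with $|p_i|>|p_j|$ lies in $G_0$ exactly when $s_i=+1$. Toggling it therefore subtracts $s_i(\one_i+\one_j)$ from $\deg G_0$, and $\sigma$ maps this vector to $e_{|p_i|}+s_is_je_{|p_j|}$. Hence
\[ \partial X(G)=\sigma(\deg G_0-\deg G). \]
Set $b=\sigma(\deg G_0-d)$. The realizations of $d$ correspond to the defect-free flows with supply $b$. Such a flow exists and has at most $n(n-1)$ arcs, so $b$ is admissible.

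\begin{proposition}\label{prop:repair}
We have $N(d)\le Z(b)\le2N(d)$.
\end{proposition}

\begin{proof}
Only the upper bound needs proof. Let $\cR$ be the set of $\beta\in\Z^n$ with $\|\beta\|_1=2$ and $\langle p,\beta\rangle>0$. By \eqref{eq:threshold}, its elements are of three types:
\begin{center}
\begin{tabular}{lll}
(A) & $\one_i-\one_j$ & with $i<j$;\\
(B) & $\one_i+\one_j$ & with $i\le j\le d_i+1$;\\
(C) & $-\one_i-\one_j$ & with $i\le j$ and $j\ge d_i+2$.
\end{tabular}
\end{center}
Two elements \emph{conflict} if they have opposite signs in some coordinate. Their sum is then nonzero and has even norm at most two, so it again lies in $\cR$.

We claim that if $\deg G-d$ is a sum of $k$ elements of $\cR$, then at most $3k$ toggles turn $G$ into a realization of $d$. It suffices to show that three toggles reduce the number of summands.

\emph{Case 1: two summands conflict, or some summand has type (A).} If there is a conflict, merge the two summands. Otherwise, a summand $\one_i-\one_j$ gives
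\[ \deg_G(i)\ge d_i+1\ge d_j+1\ge\deg_G(j)+2. \]
So at least two vertices $z\notin\{i,j\}$ are adjacent to $i$ and not to $j$. Since $F$ is a matching, one of them has $jz\notin F$. Replacing $iz$ by $jz$ removes the summand, using two toggles.

\emph{Case 2: otherwise.} A summand of type (B) gives $\deg_G(i)\ge d_i+1\ge j$, so $i$ has a neighbor $z\ge j$. Deleting $iz$ turns the summand into $\one_j-\one_z$. A summand of type (C) gives $\deg_G(i)\le d_i-1\le j-3$. Then at least two of the $j-1$ vertices $z\le j$ other than $i$ are not adjacent to $i$, and one of them has $iz\notin F$. Adding $iz$ turns the summand into $\one_z-\one_j$. In either situation the new summand is zero, or has type (A) and Case 1 applies. This proves the claim.

Now let $X$ be a flow with supply $b$ and $k$ defects. Removing the defects leaves $X(G)$ for some $G$, and
\[ \deg G-d=\sum_{\text{defects }u\to v}\sigma^{-1}(e_u-e_v). \]
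Each term has inner product $u-v>0$ with $p$. The terms with $v>0$ lie in $\cR$. The terms with $v=0$ have norm one, and there is an even number of them because $\deg G$ and $d$ both have even sums. Adding them in pairs gives elements of $\cR$. By the claim, $G$ is within $3k$ toggles of a realization.

There are thus at most $n^{6k}N(d)$ choices for $G$, and at most $m^k$ for the defects. Therefore $Z(b)\le N(d)\sum_{k\ge0}(\eta mn^6)^k=2N(d)$.
\end{proof}

\subsection{Sampling with a Known Potential}

In this subsection the network is arbitrary, $b$ is admissible, and $Y$ is its potential.

\begin{lemma}\label{lem:stable}
For $u>v$ we have $Y_u\ge Y_v-\log K$. Moreover, for every integer vector $x$,
\[ Z(x)\le K^{2\|x-b\|_1}\cdot2^{\langle Y,\,x-b\rangle}\cdot Z(b). \]
\end{lemma}

\begin{proof}
Adding a spare arc $u\to v$ maps flows with supply $b+e_v$ to flows with supply $b+e_u$. The map is at most $m$-to-one and multiplies weights by $\eta$. This proves the first claim.

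Next we show that for distinct nodes $a$ and $c$,
\begin{equation}\label{eq:onestep}
Z(b+e_a-e_c)\le K\cdot2^{Y_a-Y_c}Z(b).
\end{equation}
This is clear if $c=\ell$. Otherwise apply Proposition~\ref{prop:exchange} to $b+e_c$ and $b+e_a-e_c$ at the coordinate $c$. The node that it provides is $\ell$ or $a$, and in both cases
\[ Z(b+e_c)\,Z(b+e_a-e_c)\le K\cdot Z(b)\,Z(b+e_a), \]
which is \eqref{eq:onestep}.

If $x\ne b$, apply Proposition~\ref{prop:exchange} to $(x,b)$ or to $(b,x)$. We obtain a vector $\beta=e_a-e_c$ such that $\|x-\beta-b\|_1<\|x-b\|_1$ and $Z(x)Z(b)\le KZ(x-\beta)Z(b+\beta)$. By \eqref{eq:onestep}, $Z(x)\le K^22^{\langle Y,\beta\rangle}Z(x-\beta)$. The lemma follows by induction on $\|x-b\|_1$.
\end{proof}

Corollary~\ref{cor:stable} follows from Lemma~\ref{lem:stable} and Proposition~\ref{prop:repair}, because $N(d')\le Z(b+\sigma(d-d'))$ in the network $\cN$.

Call an integer vector $y$ a \emph{guess} if $y_\ell=0$ and $\|y-Y\|_\infty\le4\log K$.

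\begin{proposition}\label{prop:gadget}
Suppose that we are given a guess $y$, and let $x=b+e_a$ for some $a\in[\ell,r]$. Then we can sample a flow with supply $x$ proportionally to its weight, and estimate $Z(x)$, with error $\epsilon$, in depth $O(\log^2(K/\epsilon))$ and work $\poly(K/\epsilon)$.
\end{proposition}

\begin{proof}
Put $\tilde Z(x')=2^{-\langle y,x'\rangle}Z(x')$. Lemma~\ref{lem:stable} gives $\tilde Z(x')\le K^{6\|x'-b\|_1}\tilde Z(b)$, and the definition of $Y_a$ gives $\tilde Z(b)\le K^4\tilde Z(x)$. Hence
\begin{equation}\label{eq:tilted}
\tilde Z(x')\le K^{6(j+1)+4}\tilde Z(x)\le K^{16j}\tilde Z(x)\qquad\text{if }j\ge1\text{ and }\|x'-x\|_1\le j.
\end{equation}

We build a weighted version $H$ of Tutte's gadget \cite{Tut54}. Let $t=1/(4mK^{16})$.
\begin{itemize}
\item Each node $z>\ell$ becomes $D_z=x_z+\operatorname{indeg}(z)$ vertices, called its \emph{slots}.
\item Each arc $u\to v$ becomes a vertex. It is joined to every slot of $u$ with weight $2^{y_v-y_u}$, multiplied by $\eta$ if the arc is spare. If $v>\ell$, it is also joined to every slot of $v$ with weight $1$.
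\item The two twins of a pair are joined with weight $1-\eta^2$.
\item Twins have vertex weight $\eta$, and the other arcs entering the sink have vertex weight $1$. All remaining vertices have weight $t$ and are called \emph{required}.
\end{itemize}
In a flow with supply $x$, the number $D_z$ counts the used arcs leaving $z$ and the unused arcs entering $z$. So $D_z\ge0$ and $\sum_zD_z\le m$, and $H$ has at most $2m$ vertices. By Lemma~\ref{lem:stable}, its edge weights are at most $K^9$. Theorem~\ref{thm:matchings} therefore applies with $\Lambda=1/t$.

Given a matching of $H$, let $X$ be the set of arcs matched to a slot of their tail, and let $U$ be the set of unmatched required vertices. Suppose that $U$ contains $h_z$ slots of $z$ and $g_z$ arcs entering $z$. Counting the occupied slots of $z$ gives
\[ (\partial X)_z=x_z-h_z+g_z. \]
So $\partial X$ is a vector $x^U$ determined by $U$, and $\|x^U-x\|_1\le|U|$. If a pair $(U,X)$ occurs, the matchings that produce it have total weight
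\[ t^{|U|}\cdot2^{-\langle y,x^U\rangle}\,w(X)\prod_z(D_z-h_z)!. \]
Here a pair of twins contributes an extra factor $\eta$ if exactly one of them is in $X$, and the factor $(1-\eta^2)+\eta^2=1$ if neither is.

With $U=\emptyset$, every flow with supply $x$ occurs. These matchings have total weight $\tilde Z(x)\prod_zD_z!$, and they induce the desired distribution on flows. By \eqref{eq:tilted}, the total weight of all matchings is at most
\[ \sum_U(tK^{16})^{|U|}\le\Big(1+\frac1{4m}\Big)^{2m}<2 \]
times as large. So $U=\emptyset$ has probability at least $1/2$. To sample, draw $O(\log(1/\epsilon))$ matchings in parallel and use the first one with $U=\emptyset$. To estimate $Z(x)$, estimate the total weight of matchings of $H$ and the probability that $U=\emptyset$.
\end{proof}

\subsection{Computing the Potential by Doubling}

We return to the network $\cN$ on $[0,n]$, with supply $b$ and potential $Y$. For $0\le\ell<r\le n$, the \emph{window} $\cN^{\ell,r}$ is the network on $[\ell,r]$ formed by the non-twin arcs of $\cN$ with both ends in $[\ell,r]$. We give it the supply whose fluxes are $\phi_k(b)$ for $k\in(\ell,r]$. This supply is admissible. Let $Y^{\ell,r}$ be its potential.

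The following lemma is what makes the potential computable in few rounds. We prove it in Section~\ref{sec:locality}.

\begin{lemma}\label{lem:locality}
For every $u\in[\ell,r]$, we have $|Y^{\ell,r}_u-(Y_u-Y_\ell)|\le\log K$.
\end{lemma}

\begin{proposition}\label{prop:doubling}
With probability at least $1-\epsilon$, we can compute a guess for $\cN$ in depth $O(\log n\cdot\log^2(n/\epsilon))$ and work $\poly(n/\epsilon)$.
\end{proposition}

\begin{proof}
Split $[0,n]$ recursively, replacing $[\ell,r]$ by $[\ell,c]$ and $[c,r]$ with $c=\lfloor(\ell+r)/2\rfloor$, until $r=\ell+1$. We process these intervals from the bottom up, treating each level in parallel. For each interval we compute an integer vector $y^{\ell,r}$ with $y^{\ell,r}_\ell=0$ and $\|y^{\ell,r}-Y^{\ell,r}\|_\infty\le2$, as follows.
\begin{enumerate}
\item If $r=\ell+1$, set $y=0$. Otherwise set $y_u=y^{\ell,c}_u$ for $u\le c$, and $y_u=y^{\ell,c}_c+y^{c,r}_u$ for $u>c$.
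\item Apply Proposition~\ref{prop:gadget} to $\cN^{\ell,r}$ and $y$, and estimate within a factor $1\pm1/4$ all the partition functions that define $Y^{\ell,r}$. Let $y^{\ell,r}_u$ be the logarithm of the estimated ratio, rounded down.
\end{enumerate}
Step 2 has the stated accuracy, provided that $y$ is a guess for the window. We check that it is.

Let $r=\ell+1$. Lemma~\ref{lem:stable} gives $Y^{\ell,r}_r\ge-\log K$. Removing an arc from a flow is at most $m$-to-one, and it does not decrease the weight because the window has no twins. So $Y^{\ell,r}_r\le\log m$, and $y=0$ is a guess.

Let $r>\ell+1$. Lemma~\ref{lem:locality}, applied to the two halves, gives $|y_u-(Y_u-Y_\ell)|\le2\log K+4$. Applying it to $[\ell,r]$ gives $|y_u-Y^{\ell,r}_u|\le3\log K+4\le4\log K$.

At the root, $\|y^{0,n}-Y\|_\infty\le\log K+2$, so $y^{0,n}$ is a guess for $\cN$. There are $O(\log n)$ levels and $O(n\log n)$ estimates. We run each with error $\epsilon/\poly(n)$ and take a union bound.
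\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Construct $\cN$ and compute a guess by Proposition~\ref{prop:doubling}. By Proposition~\ref{prop:gadget}, we can then estimate $Z(b)$ and sample flows with supply $b$. By Proposition~\ref{prop:repair}, an exact sample is defect-free with probability $N(d)/Z(b)\ge1/2$. Conditioned on this event, it encodes a uniformly random realization.

Draw $\poly(1/\epsilon)$ flows in parallel, running all subroutines with error a sufficiently high constant power of $\epsilon$. Output the graph of the first defect-free flow, or an arbitrary graph if there is none. To estimate $N(d)$, multiply the estimate of $Z(b)$ by the fraction of defect-free flows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:locality}}\label{sec:locality}

We prove a statement that is symmetric in the two networks. Let $v<u$, and let $I$ be the set of nodes strictly between them. Call an arc \emph{inner} if both of its ends lie in $I$. Consider two networks that contain $[v,u]$ and have the same parameters and the same inner arcs. Let their weights be $w,w'$ and their partition functions $Z,Z'$. Suppose that their admissible supplies satisfy $\phi_k(b)=\phi_k(b')$ for all $k\in(v,u]$. We show that
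\begin{equation}\label{eq:locality}
Z(b+e_u)\,Z'(b'+e_v)\le K\cdot Z(b+e_v)\,Z'(b'+e_u).
\end{equation}
The lemma follows by taking $v=\ell$ and applying \eqref{eq:locality} to $\cN$ and $\cN^{\ell,r}$ in both orders.

\paragraph{Finding a trail.}
Let $X$ be a flow of the first network with supply $b+e_u$, and $X'$ a flow of the second with supply $b'+e_v$. Form a digraph $D(X,X')$ from the arcs of $X$ and the reversed arcs of $X'$, omitting the inner arcs that lie in both. Non-inner arcs of the two networks are regarded as distinct.

For $z\in I$ we have $b_z=\phi_z(b)-\phi_{z+1}(b)=b'_z$, so the nodes of $I$ are balanced. Let $R(X,X')$ be the number of routings. Exactly $\phi_u(b)+1$ arcs of $D(X,X')$ leave the set $\{z:z\ge u\}$, and $\phi_u(b')=\phi_u(b)$ arcs enter it. So every routing has an open trail that starts at a node $z\ge u$ and ends at a node $z'\le v$. Its first arc $f$ and its last arc $g$ point downward, so both belong to $X$. All its other arcs are inner. It is possible that $f=g$.

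Let $\mathcal{T}_{f,g}$ be the set of triples $(X,X',\pi)$ in which the routing $\pi$ has such a trail from $f$ to $g$. Then
\begin{equation}\label{eq:triples}
Z(b+e_u)\,Z'(b'+e_v)\le\sum_{f,g}\ \sum_{(X,X',\pi)\in\mathcal{T}_{f,g}}\frac{w(X)w'(X')}{R(X,X')}.
\end{equation}

\paragraph{Exchanging the inner arcs.}
Fix $f$ and $g$. Move each inner arc of the trail from the flow that contains it to the other flow, and call the result $(X_1,X_1')$. No inner arc enters a sink, so none is a twin, and $w(X_1)w'(X_1')=w(X)w'(X')$.

The map $(X,X',\pi)\mapsto(X_1,X_1',\pi)$ is injective, because $\pi$ retraces the trail from $f$. Moreover, $\pi$ is a routing of the digraph obtained from $D(X_1,X_1')$ by reversing the arcs in $\{f,g\}$. That digraph is determined by $(X_1,X_1')$ and has exactly $R(X,X')$ routings. Therefore the inner sum in \eqref{eq:triples} is at most the sum of $w(X_1)w'(X_1')$ over the distinct pairs $(X_1,X_1')$ that arise.

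\paragraph{Repairing the ends.}
Remove $f$ and $g$ from $X_1$. Together with the exchange, this subtracts $e_z-e_{z'}$ from the supply of $X$. Now add spare arcs $z\to u$ and $v\to z'$, omitting either one if its ends coincide. The resulting flow has supply $b+e_v$.

If $f\ne g$, write $f=(z\to a)$ and $g=(c\to z')$. Then $\partial X_1'=b'+e_v+e_a-e_c$, and we add spare arcs $u\to a$ and $c\to v$ to $X_1'$. If $f=g$, we add one spare arc $u\to v$. The resulting flow has supply $b'+e_u$.

The spare arcs that we need are available, since the final fluxes are at most $Q$. The repair adds or removes at most six arcs, so it multiplies the product of the weights by at least $\eta^6$. For fixed $f$ and $g$ it is at most $m^4$-to-one, since it can be undone once the added arcs are named. There are at most $m^2$ choices of $(f,g)$. So the right side of \eqref{eq:triples} is at most $m^6\eta^{-6}Z(b+e_v)Z'(b'+e_u)$, which proves \eqref{eq:locality}. \qed

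\section{Parallel Sampling of Weighted Matchings}\label{sec:matchings}

In this section we prove Theorem~\ref{thm:matchings}. For a graph $H$ with positive edge weights, let $\mu_t=\mu_t^H$ be the distribution on matchings in which every vertex has weight $t$. Fix $\theta=2^{-10}$.

\begin{definition}
Given matchings $A$ and $B$, mark each vertex unmatched by $B$ independently with probability $\theta$. In each component of $A\cup B$ that has no mark, swap the edges of $A$ and $B$. Call the resulting pair $(A',B')$, and put $\Cross(A,B)=A'$.
\end{definition}

The components are paths, cycles and isolated vertices. So $\Cross$ can be computed in logarithmic depth by pointer jumping.

\begin{lemma}\label{lem:cross}
Let $t>0$ and $t'=t/(1-\theta)$. For any independent random matchings $A$ and $B$,
\[ \KL(\Cross(A,B)\,\|\,\mu_t)\le\tfrac14\KL(A\,\|\,\mu_t)+73\KL(B\,\|\,\mu_{t'}). \]
\end{lemma}

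\begin{proof}[Proof of Theorem~\ref{thm:matchings}]
Multiply each edge weight by $\Lambda^{-4}$ and divide it by the weights of its two ends. The edge weights are now at most $1$, and the target distribution is $\mu_{\Lambda^{-2}}$. Put $t_i=(1-\theta)^{i-L}\Lambda^{-2}$, where $L=O(\log\Lambda)$ is large enough that $t_0\ge\Lambda$.

We can sample from $\mu_{t_0}$ by rejection. Include each edge independently, with odds equal to its weight divided by $t_0^2$, and accept if the result is a matching. The result is empty with probability at least $1/2$, so logarithmically many parallel trials suffice.

Define random matchings $M_{i,j}$ recursively. Let $M_{0,j}\sim\mu_{t_0}$, let $M_{i,0}=\emptyset$ for $i\ge1$, and let
\[ M_{i,j}=\Cross(M_{i,j-1},M_{i-1,j})\qquad(i,j\ge1), \]
where the two arguments are generated independently. Put $\kappa_{i,j}=\KL(M_{i,j}\,\|\,\mu_{t_i})$. Then $\kappa_{0,j}=0$ and $\kappa_{i,0}\le\Lambda^2\ln(1+\Lambda^4)$. Lemma~\ref{lem:cross} gives $\kappa_{i,j}\le\kappa_{i,j-1}/4+73\kappa_{i-1,j}$, so by induction
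\[ \kappa_{i,j}\le146^i\,2^{-j}\,\Lambda^2\ln(1+\Lambda^4). \]
By Pinsker's inequality, $M_{L,J}$ has error $\epsilon/2$ for some $J=O(\log(\Lambda/\epsilon))$. The recursion is a binary tree of height at most $L+J$, so it has polynomial size. We evaluate it level by level, spending the remaining $\epsilon/2$ on failed rejection trials and inexact coins.

For counting, we use the usual telescoping product \cite{JVV86}. Let $H_k$ contain the first $k$ edges of $H$. The ratio of the total weights of $H_{k-1}$ and $H_k$ is the probability that a random matching of $H_k$ avoids the $k$th edge. This is at least $1/(1+\Lambda^4)$, so all ratios can be estimated at once from polynomially many samples.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cross}]
We use induction on the number of vertices, the empty graph being trivial. Fix a vertex $v_0$. Let $W$ be the vertex set of its component in $A\cup B$. The \emph{record} $\Gamma=\Gamma(A,B)$ consists of $W$ and the restrictions of $A$ and $B$ to $W$. We write $A_\out$ and $B_\out$ for the restrictions to $H-W$.

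\paragraph{Exploring one component.}
Starting from $v_0$, ask for the partner of each discovered vertex in the first matching and then in the second, in a fixed order. This is a decision tree whose leaves are the possible records. We select the nodes that query the first matching. Reaching a node is the intersection of an event about $A$ and an event about $B$. So independent matchings remain independent conditioned on any node.

Let $\rho$ be the law of the record under $\mu_\tau\times\mu_{\tau'}$, for some $\tau,\tau'>0$. For any random pair $(A,B)$, possibly dependent, whose record has law $f\rho$, we claim that
\begin{equation}\label{eq:chain}
\KL(A\,\|\,\mu_\tau)\le\Ent^*_\rho(f)+\E\,\KL\big((A_\out\mid\Gamma)\,\big\|\,\mu_\tau^{H-W}\big),
\end{equation}
with equality if $A$ and $B$ are independent.

To see this, attach to each node the relative entropy of the conditional law of $A$, with respect to $\mu_\tau$ conditioned on the answers about the first matching. At a selected node, the chain rule splits this quantity into its expectation over the children and the relative entropy of the next answer. The reference law of that answer is its conditional law under $\rho$. So these last terms, weighted by the probabilities of the nodes, sum to $\Ent^*_\rho(f)$. At any other node the reference measure does not change. There the quantity is at most its expectation over the children, by convexity, with equality under independence. Summing over the tree gives \eqref{eq:chain}.

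\paragraph{The effect of a swap.}
Now let $A$ and $B$ be independent. Let $q$ be the law of the record under $\mu_t\times\mu_{t'}$, and let $fq$ be the law of $\Gamma(A,B)$. Write $\bar\Gamma$ for the record with the two matchings interchanged, and put $\bar q(\Gamma)=q(\bar\Gamma)$ and $\bar f(\Gamma)=f(\bar\Gamma)$. Applying \eqref{eq:chain} to $(A,B)$ and to $(B,A)$ gives
\begin{align*}
\alpha&:=\Ent^*_q(f)=\KL(A\,\|\,\mu_t)-\E\,\KL\big((A_\out\mid\Gamma)\,\big\|\,\mu_t^{H-W}\big),\\
\beta&:=\Ent^*_{\bar q}(\bar f)=\KL(B\,\|\,\mu_{t'})-\E\,\KL\big((B_\out\mid\Gamma)\,\big\|\,\mu_{t'}^{H-W}\big).
\end{align*}
By the chain rule for the pair $(A,B)$, we have $\Ent_q(f)=\Ent_{\bar q}(\bar f)=\alpha+\beta$.

Suppose that $A$ leaves $i$ vertices of $W$ unmatched and $B$ leaves $j$. Then $i,j\le2$, and the component is swapped with probability $s(\Gamma)=(1-\theta)^j\ge1-2\theta$. The probability $q(\Gamma)$ is $t^i(t')^j$ times a factor that is the same for $\Gamma$ and $\bar\Gamma$. Since $(1-\theta)t'=t$, we obtain
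\[ q(\Gamma)s(\Gamma)=q(\bar\Gamma)s(\bar\Gamma),\qquad\text{and in particular}\qquad|q/\bar q-1|\le3\theta. \]
Hence the new record $\Gamma'=\Gamma(A',B')$ has law $f'q$, where
\[ f'=(1-s)f+s\bar f=(1-2\theta)\bar f+2\theta h \]
and $h$ lies between $f$ and $\bar f$ at every leaf. Using $q\le2\bar q$,
\[ \Ent^*_q(h)\le\E_q\psi(h,1)\le\E_q\psi(f,1)+\E_q\psi(\bar f,1)\le3(\alpha+\beta). \]
Proposition~\ref{prop:perturb} gives $\Ent^*_q(\bar f)\le72\beta+9\cdot2^{14}\theta^2(\alpha+\beta)$. By convexity,
\begin{equation}\label{eq:component}
\Ent^*_q(f')\le72\beta+(9\cdot2^{14}\theta^2+6\theta)(\alpha+\beta)\le\tfrac14\alpha+73\beta.
\end{equation}

\paragraph{The rest of the graph.}
Condition on $\Gamma$ and on the marks in $W$. These determine $\Gamma'$, which has the same vertex set $W$. Under this conditioning $A_\out$ and $B_\out$ are independent, and $A'_\out=\Cross(A_\out,B_\out)$ in $H-W$. By convexity and the induction hypothesis,
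\[ \E\,\KL\big((A'_\out\mid\Gamma')\,\big\|\,\mu_t^{H-W}\big)\le\tfrac14\big(\KL(A\,\|\,\mu_t)-\alpha\big)+73\big(\KL(B\,\|\,\mu_{t'})-\beta\big). \]
Add this to \eqref{eq:component}, and apply \eqref{eq:chain} to $(A',B')$.
\end{proof}

\section{Missing Proofs}\label{sec:proofs}

It remains to prove the two propositions from the preliminaries.

\begin{proof}[Proof of Proposition~\ref{prop:perturb}]
Write $\rho'=(1+\delta k)\rho$ with $|k|\le1$, and put $\rho_s=(1+sk)\rho$ for $|s|\le1/2$. Fix a selected node $z$ and a child $z'$. Let
\[ a_s=f_{\rho_s}(z'),\qquad b_s=f_{\rho_s}(z),\qquad T(s)=\rho_s(z')\,\psi(a_s,b_s). \]
If $b_0=0$ then $T$ vanishes identically, so assume that $b_0>0$. By Taylor's formula,
\[ \psi(a,b)=(a-b)^2\,\omega(a,b),\qquad\text{where}\quad\omega(a,b)=\int_0^1\frac{1-\xi}{(1-\xi)b+\xi a}\,d\xi. \]
Therefore $T(s)=C(s)P(s)^2$, where
\[ C(s)=\frac{\omega(a_s,b_s)}{\rho_s(z')\rho_s(z)^2},\qquad P(s)=(f\rho_s)(z')\cdot\rho_s(z)-(f\rho_s)(z)\cdot\rho_s(z'). \]
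We have $\rho/2\le\rho_s\le3\rho/2$. So $a_s$ and $b_s$, and hence $\omega(a_s,b_s)$, are within a factor $3$ of their values at $s=0$. It follows that $C(s)/C(0)\in[1/24,24]$.

The function $P$ is a polynomial of degree at most two. By interpolation,
\[ P(\delta)=(1-4\delta^2)P(0)+\delta(1+2\delta)P(\tfrac12)-\delta(1-2\delta)P(-\tfrac12). \]
Thus $P(\delta)^2\le3P(0)^2+12\delta^2\big(P(\tfrac12)^2+P(-\tfrac12)^2\big)$, and so
\[ T(\delta)\le72\,T(0)+12\cdot24^2\,\delta^2\big(T(\tfrac12)+T(-\tfrac12)\big). \]
Summing over $z$ and $z'$ gives
\[ \Ent^*_{\rho'}(f)\le72\,\Ent^*_\rho(f)+2^{13}\delta^2\big(\Ent_{\rho_{1/2}}(f)+\Ent_{\rho_{-1/2}}(f)\big). \]
Bound both entropies on the right by taking $c$ to be the $\rho$-average of $f$. Since $\rho_{1/2}+\rho_{-1/2}=2\rho$, their sum is at most $2\Ent_\rho(f)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exchange}]
We may assume that $Z(x)Z(x')>0$. For flows $X$ and $X'$ with supplies $x$ and $x'$, form a digraph from the arcs of $X\setminus X'$ and the reversed arcs of $X'\setminus X$. Add a new node $*$. For each $z>\ell$, add $x_z-x'_z$ auxiliary arcs $*\to z$ if this number is positive, and $x'_z-x_z$ auxiliary arcs $z\to*$ otherwise. The auxiliary arcs depend only on $x$ and $x'$, and at most $m$ of them enter $*$. All nodes of $I=(\ell,r]$ are now balanced.

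Give each triple $(X,X',\pi)$, where $\pi$ is a routing, the mass $w(X)w(X')$ divided by the number of routings. The total mass is $Z(x)Z(x')$.

Fix one auxiliary arc $*\to a$ and follow its trail. The trail ends either with an auxiliary arc $c\to*$, in which case $x_c<x'_c$, or at the sink, in which case we put $c=\ell$. Classify the triples by the final auxiliary arc, with one extra class for the sink. Some class has mass at least $Z(x)Z(x')/(m+1)$. Fix this class.

Move each non-auxiliary arc of the trail to the other flow. The new flows $X_1$ and $X_1'$ have supplies $x-e_a+e_c$ and $x'+e_a-e_c$. The trail stops as soon as it reaches the sink, so it contains at most one twin. Hence $w(X)w(X')\le\eta^{-2}w(X_1)w(X_1')$.

The map $(X,X',\pi)\mapsto(X_1,X_1',\pi)$ is injective, because $\pi$ retraces the trail. Within our class, the digraph with the trail reversed is determined by $(X_1,X_1')$. It has $\pi$ as a routing, and it has the same number of routings as before. So the mass of the class is at most $\eta^{-2}Z(x-e_a+e_c)Z(x'+e_a-e_c)$. Finally, $(m+1)\eta^{-2}\le K$.
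\end{proof}

\section{Conclusion}

We have placed sampling and approximate counting of graphs with given degrees in $\RNC$, for all undirected, bipartite and directed degree sequences. Our work bound is far from optimal, mainly because the tree in Section~\ref{sec:matchings} never reuses a sample. It would be interesting to know whether polylogarithmic depth is possible with nearly linear work.

Our algorithm needs to know the order of the nodes in advance, and for degree sequences the degrees supply it. For perfect matchings of a general bipartite graph, no such order is apparent. Can one be found in parallel, and does this lead to an $\RNC$ approximation of the permanent?

\end{document}
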